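\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\OO{{\mathcal O}}
\def\FF{{\mathcal F}}
\def\TT{{\mathcal T}}
\def\Sy{{\mathcal S}}
\def\q{{\mathfrak q}}
\def\QQ{{\mathfrak Q}}
\def\g{{\mathfrak g}}
\def\Nm{{\rm N}}
\def\Gal{{\rm Gal}}
\def\gr{{\rm gr}}
\def\hgt{{\rm ht}}
\def\EE{{\mathsf E}}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Question}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title{On the finiteness of $p$-class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$. We prove that no algorithm can decide whether the $p$-class field tower of a number field is finite. To each Turing machine we attach a totally real, tamely ramified number field whose tower is finite exactly when the machine halts. The infinite towers so obtained satisfy the unramified Fontaine--Mazur conjecture: no open subgroup of their Galois group has an infinite $p$-adic analytic quotient. Infinitely many of them have a Galois group that is not virtually Golod--Shafarevich. The same statements hold for the tame groups $G_S^T$ over any fixed number field. Our main tool is a class of pro-$p$ groups whose finiteness can be read from the quadratic parts of their relations.
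\end{abstract}

\maketitle

Let $K$ be a number field and $p$ a prime. Hajir, Larsen, Maire and Ramakrishna \cite{HLMR} ask which finitely generated pro-$p$ groups are Galois groups of tame extensions of $K$, and they realize a large class of them by allowing infinitely many primes to ramify. Our subject is the finitely ramified case. For a finite set $S$ of primes not above $p$, let $G_{K,S}$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S$. When $S=\emptyset$ this extension is the $p$-class field tower of $K$. The most basic problem about these groups is the following.

\begin{Question} How can one tell whether $G_{K,S}$ is finite?
\end{Question}

Three remarks put the problem in context.

$-$ If $G_{K,S}$ is finite, one finds this out by computing successive class fields.

$-$ Since \cite{GS}, the standard way to prove that $G_{K,S}$ is infinite has been to exhibit an open subgroup that is Golod--Shafarevich. The last paragraph of \cite{HLMR} points to the lack of examples of any other kind, and Boston \cite{Bo2} has proposed that infinite tame groups are always virtually Golod--Shafarevich. If so, the Question would be settled by an algorithm; see Lemma \ref{lemm:semi}.

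$-$ The tame Fontaine--Mazur conjecture \cite[Conjecture 5a]{FM} predicts that $G_{K,S}$ has no infinite $p$-adic analytic quotient. Special analytic quotients, such as uniform ones, have been excluded in various situations by Boston \cite{Bo1}, Labute \cite{Lab} and Feuerpfeil \cite{Feu}, among others. We know of no infinite $G_{K,S}$ in the literature for which all of them have been excluded.

\medskip

We show that the Question has no general answer.

\begin{Theorem}\label{ThA}
Let $p$ be any prime. There is an algorithm which attaches to every Turing machine $M$ a number field $L_M$ whose $p$-class field tower is finite if and only if $M$ halts. The field $L_M$ is totally real, has $p$-power degree, and is tamely ramified over $\Q$.

In particular, no algorithm decides whether the $p$-class field tower of a given number field is finite.
\end{Theorem}

Here is the strategy. With Chebotarev's theorem we can prescribe the quadratic terms of the relations of a tame Galois group, but we have no control of the higher terms. These could make the group finite even when its quadratic relations define an infinite object. We therefore need quadratic relations that withstand every perturbation.
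\begin{itemize}
\item We encode $M$ in a quadratic algebra $B$ that is finite-dimensional exactly when $M$ halts.
\item We form the Segre product $A$ of $B$ with a free algebra of large rank. The commutators of $5\times5$ matrices over $A$ give quadratic relations on some number $d$ of generators. A pro-$p$ group with these quadratic relations, and with $O(d^2)$ relations in all, is finite exactly when $B$ is finite-dimensional. The reason is that the unknown higher terms can all be absorbed by the free factor.
\item We realize such a group over a base field of degree $O(d^2)$, whose units supply the relations.
\end{itemize}

\begin{Corollary}\label{CorB}
1) The length of a finite $p$-class field tower is not bounded by any computable function of the discriminant of the base field.

\noindent 2) If ZFC is consistent, there is a number field whose $p$-class field tower is infinite but cannot be proved infinite in ZFC.
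\end{Corollary}

The same quadratic relations restrict the quotients of the tower group.

\begin{Theorem}\label{ThC}
No open subgroup of $G_{L_M,\emptyset}$ has an infinite $p$-adic analytic quotient. Thus for every $p$ there are infinite $p$-class field towers in which the Fontaine--Mazur conjecture for unramified pro-$p$ extensions holds over every finite layer.
\end{Theorem}

We do use the Golod--Shafarevich inequality, but only for a quotient of the auxiliary free algebra. It need not apply to the Galois group.

\begin{Theorem}\label{ThD}
For infinitely many of the fields $L_M$, the group $G_{L_M,\emptyset}$ is infinite and is not virtually Golod--Shafarevich.
\end{Theorem}

So the virtual Golod--Shafarevich conjecture fails for general number fields. If a finite set $T$ of primes is required to split completely, the base field may be fixed in advance.

\begin{Theorem}\label{ThE}
Let $K$ be any number field and $p$ any prime. There is an algorithm which attaches to every Turing machine $M$ finite sets $S$ and $T$, with $S$ tame, such that $G_{K,S}^T$ is finite if and only if $M$ halts. No open subgroup of $G_{K,S}^T$ has an infinite $p$-adic analytic quotient. For infinitely many of these pairs $(S,T)$ the group $G_{K,S}^T$ is infinite and is not virtually Golod--Shafarevich.
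\end{Theorem}

The degree of $L_M$ depends on $M$. We obtain nothing about $p$-class field towers of fields of a fixed degree, about the groups $G_{\Q,S}$, or about the full Hilbert class field tower.

\medskip

Our use of units follows the spirit of Ozaki's theorem that every finite $p$-group is a $p$-class tower group \cite{Oz}, and of its proof in \cite{HMR}. The degrees of the fields constructed there are much too large for our count of relations. The algebra $B$ comes from the self-simulation method of G\'acs \cite{Ga} and of Durand, Romashchenko and Shen \cite{DRS}. When $M$ does not halt, the monomials of $B$ form an infinite finitely presented nil semigroup. The first such semigroup is due to Ivanov-Pogodaev and Kanel-Belov \cite{IK}; see also the finitely presented nil algebra and periodic group of \cite{OAI}. Our matrix relations are those of Steinberg Lie algebras \cite{KL}, and the induction in Lemma \ref{lemm:steinberg} is of the kind used to present Steinberg groups \cite{KM}.

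\medskip

The arithmetic is in \S\ref{sec:one}, and the algebra $B$ is built in \S\ref{sec:two}. The finiteness criterion, Theorem \ref{theo:criterion}, is proved in \S\ref{sec:three}. We combine the three in \S\ref{sec:four}.

\vskip1em
{\bf Notations.} The prime $p$ is arbitrary, and $p=2$ is allowed. Subgroups of pro-$p$ groups are closed and homomorphisms are continuous.

$\bullet$ For a pro-$p$ group $G$, $d(G)$ and $r(G)$ are the generator and relation ranks, $\Phi(G)$ is the Frattini subgroup, $(\gamma_m(G))$ is the lower central series and $(D_m(G))$ is the Zassenhaus filtration. The groups $\gr_m(G)=\gamma_m(G)/\gamma_{m+1}(G)$ form a graded Lie ring $\gr(G)$, generated in degree one.

$\bullet$ $\FF_n$ is the free pro-$p$ group on $x_1,\dots,x_n$. For $1\ne y\in\FF_n$, $\deg y$ is the largest $m$ with $y\in D_m(\FF_n)$. A pro-$p$ group is {\it Golod--Shafarevich} if it has a presentation $\langle x_1,\dots,x_n\mid Y\rangle$ with $1-nt+\sum_{y\in Y}t^{\deg y}<0$ for some $t\in(0,1)$. Such a group is infinite \cite{Er}.

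$\bullet$ For a number field $F$, $G_F$ is the absolute Galois group, $\OO_F^\times$ is the unit group, and $U_F=\prod_\q\OO_\q^\times$ is the product of the local unit groups at the finite primes. A prime is {\it tame} if its norm is $1$ mod $p$.

$\bullet$ $K_S^T$ is the maximal pro-$p$ extension of $K$ that is unramified outside $S$ and in which the real places and the primes of $T$ split completely. Set $G_{K,S}^T=\Gal(K_S^T/K)$. We omit $T$ when it is empty.

$\bullet$ A {\it quadratic algebra} is a graded associative $\F_p$-algebra $B=\bigoplus_{m\geq1}B_m$, generated by a finite-dimensional space $B_1\neq0$ and defined by relations of degree two.

$\bullet$ Number fields are given by polynomials. Unit groups and ray class fields are computable \cite{Co}. The machine $M$ is always run on the empty input.

\section{Tame extensions with prescribed quadratic relations}\label{sec:one}

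\subsection{The groups $H_W$}\label{sub:HW}

Let $V$ be an $\F_p$-vector space with basis $v_1,\dots,v_d$. Give $H=V\times\Lambda^2V$ the group law
$$(a,z)(b,z')=\Big(a+b,\ z+z'+\sum_{i<j}a_ib_j\,v_i\wedge v_j\Big).$$
The commutator of $(a,z)$ and $(b,z')$ is $(0,a\wedge b)$, and every $(v_i,z)$ has order $p$. A group of class at most two generated by $d$ elements of order $p$ has at most $\#H$ elements, so $H$ is the universal such group. For a subspace $W\subseteq\Lambda^2V$ set $H_W=H/W$.

The kernel of the map $\FF_d\to H_W$, $x_i\mapsto(v_i,0)$, is therefore normally generated by $\gamma_3(\FF_d)$ and the elements
\begin{equation}\label{eq:relators}
x_i^p\quad(1\le i\le d),\qquad \prod_{i<j}[x_i,x_j]^{w_{ij}}\quad\Big(\sum_{i<j} w_{ij}\,v_i\wedge v_j\text{ in a basis of }W\Big).
\end{equation}

\subsection{Facts from class field theory}

\begin{lemm}\label{lemm:cft} Let $F$ be a number field, with class number $h_F$.
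\begin{enumerate}
\item[$(i)$] For a finite set $S$ of tame primes, $d(G_{F,S})\ge\#S-[F:\Q]$ and $r(G_{F,S})\le d(G_{F,S})+[F:\Q]$.
\item[$(ii)$] Suppose $p\nmid h_F$, and let $Y$ be a finite $\F_p$-vector space. The Artin map identifies the homomorphisms $G_F\to Y$ unramified at the real places with the homomorphisms $U_F\to Y$ trivial on $\OO_F^\times$.
\item[$(iii)$] If $p\nmid h_F$ and $F'/F$ is a cyclic $p$-extension ramified at exactly one place, then $p\nmid h_{F'}$.
\item[$(iv)$] Let $\mathcal E$ be a subgroup of $\OO_F^\times$, and let $\lambda:\mathcal E\to\F_p$ be a homomorphism trivial on $\mathcal E\cap F^{\times p}$. There are infinitely many tame primes $\QQ$ of $F$, unramified and of degree one over $\Q$, such that $\lambda$ extends to a surjection $\OO_\QQ^\times\to\F_p$.
\end{enumerate}
\end{lemm}

\begin{proof}
$(i)$ These are Shafarevich's estimates; see \cite[Chapter 11]{Koch}.

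$(ii)$ The image of $U_F$ has index $h_F$ in the Galois group of the maximal abelian extension of $F$ unramified at the real places.

$(iii)$ See \cite[Theorem 10.4]{Wa}.

$(iv)$ As $[F(\mu_p):F]$ is prime to $p$, Kummer theory and a choice of $\mu_p\cong\F_p$ turn $\lambda$ into an element of $\Gal(F(\mu_p,\sqrt[p]{\mathcal E})/F(\mu_p))$. By Chebotarev's theorem it is the Frobenius of infinitely many primes of $F(\mu_p)$ of degree one over $\Q$. The $p$th power residue symbol at such a prime extends $\lambda$.
\end{proof}

\subsection{The realization}

\begin{prop}\label{prop:realize}
Let $K$ be a number field with $p\nmid h_K$, and let $W\subseteq\Lambda^2V$ satisfy $\dim W\le\dim\OO_K^\times/\OO_K^{\times p}$. One can effectively find an extension $L/K$ with Galois group $V$, ramified at exactly $d$ tame primes and at no real place, such that $\Gamma=\Gal(L_\emptyset/K)$ satisfies
$$\Gamma/\gamma_3(\Gamma)\cong H_W\qquad\text{and}\qquad r(\Gamma)\le 2d+[K:\Q].$$
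\end{prop}

\begin{proof}
We first build an $H$-extension of $K$ with auxiliary ramification inside $W$. We then show that the units prevent any of this ramification from being removed.

Apply Lemma \ref{lemm:cft} $(iv)$ to the coordinates of a surjection $\OO_K^\times\to W$. This gives a finite set $Z$ of tame primes and a homomorphism
$$\theta=\sum_{i<j}\theta_{ij}\,v_i\wedge v_j:\ U_K\to W,$$
depending only on the components at $Z$, such that $\theta(\OO_K^\times)=W$.

\smallskip
$\bullet$ {\it The primes.} We choose inductively distinct tame primes $\q_j\notin Z$ and characters $\chi_j:G_K\to\F_p$ ramified exactly at $\q_j$. Let $K_j$ be the fixed field of $\ker\chi_j$; its class number is prime to $p$ by Lemma \ref{lemm:cft} $(iii)$.

Suppose the choices have been made for $i<j$, and set $L_{j-1}=K_1\cdots K_{j-1}$, with $L_0=K$. Let $(\sigma_i)$ be the basis of $\Gal(L_{j-1}/K)$ dual to $(\chi_i)$. The operators
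$$\Nm_i=\sum_{a=0}^{p-1}\sigma_i^a,\qquad\partial_i=\sum_{a=0}^{p-1}a\,\sigma_i^{-a}\qquad\text{satisfy}\qquad(\sigma_i-1)\partial_i\equiv\Nm_i\pmod p.$$
For $u\in\OO_K^\times$ and $\varepsilon_i\in\OO_{K_i}^\times$ put
\begin{equation}\label{eq:lambda}
\lambda_j\Big(u\prod_{i<j}\partial_i\varepsilon_i\Big)=-\sum_{i<j}\theta_{ij}(\Nm_i\varepsilon_i).
\end{equation}
Suppose the product on the left is a $p$th power in $L_{j-1}$. Applying $\sigma_i-1$ shows that the unit $\Nm_i\varepsilon_i$ of $K$ has a $p$th root in $L_{j-1}$. This root generates an extension of $K$ unramified at $\q_1,\dots,\q_{j-1}$. The inertia groups of these primes generate $\Gal(L_{j-1}/K)$, so the root lies in $K$, and the right side of (\ref{eq:lambda}) is zero. Hence $\lambda_j$ is well defined and trivial on $p$th powers.

By Lemma \ref{lemm:cft} $(iv)$, $\lambda_j$ extends to a surjection $\OO_\QQ^\times\to\F_p$, for a prime $\QQ$ of $L_{j-1}$ above a new prime $\q_j\notin Z$ of $K$. The fields $K$ and $K_i$, $i<j$, have the same completion at $\QQ$. Taking the component at $\QQ$, we view $\lambda_j$ as a character of $U_K$ and of each $U_{K_i}$. It is trivial on $\OO_K^\times$, so by Lemma \ref{lemm:cft} $(ii)$ it defines the character $\chi_j$. Note that every unit of $K$ is a $p$th power locally at $\q_j$.

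Set $S=\{\q_1,\dots,\q_d\}$, $L=L_d$ and $\chi=\sum\chi_iv_i$. Each choice above can be made by a finite search. Fix $\tau_i$ in an inertia group of $\q_i$ in $G_K$, with $\chi(\tau_i)=v_i$.

\smallskip
$\bullet$ {\it The group $\Gamma$.} By Abhyankar's lemma, $L_\emptyset$ is the largest Galois subextension of $K_S/K$ whose ramification indices are at most $p$. So $\Gamma$ is the quotient of $G_{K,S}$ by the relations $\tau_i^p$. As $p\nmid h_K$, the $\tau_i$ generate $G_{K,S}$, and Lemma \ref{lemm:cft} $(i)$ gives the bound on $r(\Gamma)$. Moreover $\chi$ identifies $\Gamma^{ab}$ with $V$. By \S\ref{sub:HW} we have $\Gamma/\gamma_3(\Gamma)\cong H_{W'}$, where $W'$ is the kernel of the commutator map $\Lambda^2V\to\gr_2(\Gamma)$. It remains to prove $W'=W$.

\smallskip
$\bullet$ {\it The inclusion $W'\subseteq W$.} For $i<j$, the character
$$x\longmapsto\lambda_j(\partial_ix)+\theta_{ij}(\Nm_ix)$$
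of $U_{K_i}$ is trivial on global units, by (\ref{eq:lambda}). It defines $\psi_{ij}:G_{K_i}\to\F_p$, unramified outside the primes above $\q_j$ and $Z$. Its value on $(\sigma_i-1)x$ is $\lambda_j(\Nm_ix)$, and $\lambda_j\circ\Nm_i$ corresponds to the restriction of $\chi_j$ to $G_{K_i}$. Therefore
\begin{equation}\label{eq:conj}
\psi_{ij}(\tau_ih\tau_i^{-1})=\psi_{ij}(h)+\chi_j(h)\qquad(h\in G_{K_i}).
\end{equation}
Define $z_{ij}:G_K\to\F_p$ by $z_{ij}(h\tau_i^a)=\psi_{ij}(h)$ for $h\in G_{K_i}$ and $a\in\Z$. This makes sense because $\psi_{ij}$ is unramified above $\q_i$, so that $\psi_{ij}(\tau_i^p)=0$. From (\ref{eq:conj}) we get
$$z_{ij}(gg')=z_{ij}(g)+z_{ij}(g')+\chi_i(g)\chi_j(g').$$
Thus $\rho=(\chi,\sum z_{ij}\,v_i\wedge v_j)$ is a homomorphism $G_K\to H$. It is unramified outside $S\cup Z$, and each $\rho(\tau_i)$ has order $p$. On the inertia group of a prime of $Z$ it is given by $\theta$, through local reciprocity. So $\rho$ mod $W$ factors through $\Gamma$, which shows $W'\subseteq W$.

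\smallskip
$\bullet$ {\it The inclusion $W\subseteq W'$.} The map $\rho$ mod $W'$ and the natural map $G_K\to\Gamma/\gamma_3(\Gamma)=H_{W'}$ both lift $\chi$. They differ by a homomorphism $\eta:G_K\to\Lambda^2V/W'$. This $\eta$ is unramified outside $S\cup Z$, and is given by $\theta$ on the inertia at $Z$. Apply global reciprocity for $\eta$ to a unit $u$ of $K$. The primes of $S$ contribute nothing, as $u$ is a $p$th power there, so $\theta(u)\in W'$. Hence $W=\theta(\OO_K^\times)\subseteq W'$.
\end{proof}

\section{Quadratic algebras and the halting problem}\label{sec:two}

This section proves the following.

\begin{prop}\label{prop:algebra}
There is an algorithm which attaches to every Turing machine $M$ a quadratic algebra $B_M$ and a basis of its degree one part such that
\begin{enumerate}
\item[$(i)$] $B_M$ is finite-dimensional if and only if $M$ halts;
\item[$(ii)$] every nonempty word in this basis is nilpotent in $B_M$.
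\end{enumerate}
\end{prop}

\subsection{Rewriting systems}

The elements of $\Sigma_N=\{0,1\}^N$ are called {\it letters}, and a letter is {\it null} if its first bit is $1$. A {\it system} $\Sy$ on $\Sigma_N$ is a symmetric relation $\sim$ on the set of two-letter words. Two words are {\it equivalent} if one passes from one to the other by repeatedly replacing a factor $u$ by some $u'\sim u$. A word is {\it dead} if it is equivalent to a word containing a null letter, and {\it live} otherwise. Factors of live words are live. The {\it height} $\hgt(\Sy)\geq1$ is the supremum of the lengths of the live words.

The algebra of $\Sy$ is the free algebra on $\Sigma_N$ modulo the null letters and the elements $u-u'$ with $u\sim u'$. It is a quadratic algebra on the non-null letters. Dead words are zero in it, and the equivalence classes of live words form a basis. So we need a system whose height is finite exactly when $M$ halts, and in which every nonempty word has a dead power.

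We will construct systems $\Sy_N$ such that $\Sy_N$ simulates $\Sy_{N+1}$ on long blocks, unless $M$ halts within $N$ steps.

\subsection{Checking a computation reversibly}\label{sub:test}

Let $\Sy'$ be a system on $\Sigma_{N+1}$. Suppose a Turing machine $\EE$ decides its relation in at most $\Theta$ steps, where $\Theta\ge4(N+1)$. We normalize such machines to have one semi-infinite tape and to stop on its first square. A run of $\EE$ is then described by its Cook--Levin tableau \cite[\S7.4]{Si}. This is an array of $n=(\Theta+1)^2$ symbols, taken from an alphabet $\Omega$ that depends only on $\EE$.

A string of $n$ bits {\it spells} the letter of $\Sigma_{N+1}$ formed by its first $N+1$ bits. A {\it record} is an element $(x^0,x^1,\omega)$ of $\Delta=\{0,1\}^2\times\Omega$. Consider a sequence of $2n$ records. For $\epsilon=0,1$, its bits $x^\epsilon$ spell a two-letter word $u^\epsilon$. Call the sequence {\it correct} if its first $n$ symbols $\omega$ form the tableau of an accepting run of $\EE$ on $(u^0,u^1)$. Two strings of $2n$ bits can thus be completed to a correct sequence if and only if $u^0\sim u^1$.

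Correctness is the conjunction of $n+1$ conditions, each involving at most four records. An entry in the first row of the tableau must agree with the input, any other entry is determined by the three entries above it, and the last row must begin with the accepting state.

We check these conditions with a head that sweeps back and forth over the positions $1,\dots,2n$, making one round trip for each condition. Identify $\Delta$ with a cyclic group. The head carries a register with values in $\Xi=\Delta^4\times\Z/(n+2)$, initially zero. On its way right it adds the records involved in the condition to the first four coordinates. At the right end it adds $1$ to the last coordinate if the first four violate the condition. On its way left it subtracts the records again.

This procedure has the following form.
\begin{itemize}
\item At time $t=1,\dots,t_*$ the head is at position $\pi(t)$. We have $|\pi(t+1)-\pi(t)|=1$, and $\pi(t)=t$ for $t\le2n$. Also $t_*=O(n^2)$.
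\item The register satisfies $\xi_1=0$ and $\xi_{t+1}=g_t(\xi_t)$. Here $g_t$ is a {\it permutation} of $\Xi$ that depends only on $t$ and the records at $\pi(t)$ and $\pi(t+1)$.
\item The sequence of records is correct if and only if $\xi_{t_*}=0$.
\end{itemize}

\subsection{The simulation}\label{sub:sim}

\subsubsection{Cells}
Every {\it cell} carries an address in $\Z/2n$. In a row of cells with consecutive addresses, a {\it block} is an interval with addresses $1,\dots,n$ or $n+1,\dots,2n$. A {\it zone} is the union of two consecutive blocks. Each cell lies in two zones, and its address determines its position in both. A cell is of one of two kinds.
\begin{itemize}
\item An {\it idle} cell carries one bit besides its address.
\item An {\it active} cell indicates which of its two zones {\it owns} it. It also carries a record and a marker. The marker is $\triangleright$, or $\triangleleft$, or a {\it head} $(\epsilon,t,\xi)\in\{0,1\}\times\{1,\dots,t_*\}\times\Xi$.
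\end{itemize}
The {\it pattern} of a zone lists the markers of the cells it owns, with the symbol $\circ$ at its other cells. The {\it legal} patterns are
$$\circ^{2n},\qquad\triangleright^{t-1}\,(\epsilon,t,\xi)\,\circ^{2n-t}\quad(t\le2n),\qquad\triangleright^{\pi(t)-1}\,(\epsilon,t,\xi)\,\triangleleft^{2n-\pi(t)}\quad(t>2n).$$
A pair of cells is {\it admissible} if their addresses are consecutive and if, for each zone containing both, their two symbols occur at these positions in some legal pattern.

If all adjacent pairs in a zone are admissible, its pattern is legal. Indeed, the pattern cannot begin with $\triangleleft$ or end with $\triangleright$. The symbols $\circ$ and $\triangleleft$ can only be followed by themselves, and $\triangleright$ only by itself or a head. Finally, a head determines the symbol after it.

\subsubsection{Moves}
Each zone can make the following moves, and their inverses.
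\begin{itemize}
\item {\it Start.} An idle cell in position $1$, with bit $x$, becomes owned by the zone. It receives a head $(\epsilon,1,0)$ and any record with $x^\epsilon=x$.
\item {\it Step.} A head $(\epsilon,t,\xi)$ with $t<t_*$ passes to position $\pi(t+1)$ and becomes $(\epsilon,t+1,g_t(\xi))$. It leaves behind $\triangleright$ if it moved right, and $\triangleleft$ if it moved left. If $t<2n$, the cell it enters must be idle, say with bit $x$; this cell becomes owned by the zone and receives any record with $x^\epsilon=x$. No existing record changes.
\item {\it Flip.} A head $(\epsilon,t_*,0)$ becomes $(1-\epsilon,t_*,0)$.
\end{itemize}
A move involves at most two adjacent cells. It takes a legal pattern of its zone to a legal pattern, and does not change the pattern of any other zone.

A cell is described by $O(\log\Theta+\log\#\Omega)$ bits. Assume this number is at most $N-1$. We then regard cells as letters of $\Sigma_N$, using the first bit to make exactly the following cells null:
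\begin{itemize}
\item idle cells with bit $1$ in the first position of a block;
\item cells with a head $(\epsilon,1,\xi)$ where $\xi\ne0$.
\end{itemize}
Define a system $\Sy$ on $\Sigma_N$ as follows. Two admissible pairs are related if they differ by a move. Any two-letter word that is not an admissible pair of cells is related, in both directions, to $\dagger\dagger$, where $\dagger=(1,\dots,1)$. In particular, all adjacent pairs in a live word are admissible.

Suppose the two zones containing a cell have legal patterns. The {\it value} of the cell is its bit if it is idle. Otherwise it is the bit $x^\epsilon$ of its record, where $\epsilon$ is read from the head of the zone that owns it. Through these values, a block spells a letter of $\Sigma_{N+1}$. Starts, steps and their inverses change no value.

\begin{lemm}\label{lemm:sim}
\leavevmode
\begin{enumerate}
\item[$(i)$] A row of idle blocks that spells a live word of $\Sy'$ is live in $\Sy$.
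\item[$(ii)$] If a row of $k+2$ blocks is live in $\Sy$, its $k$ inner blocks spell a live word of $\Sy'$.
\item[$(iii)$] One has $n\cdot\hgt(\Sy')\le\hgt(\Sy)\le n\cdot(\hgt(\Sy')+4)$.
\item[$(iv)$] If all powers of a nonempty word $w$ are live in $\Sy$, then all powers of some shorter nonempty word are live in $\Sy'$.
\end{enumerate}
\end{lemm}

\begin{proof}
$(i)$ Let the row spell $w'$. To define the patterns of the two zones at its ends, pad it with idle cells. We claim that in every equivalent word all patterns are legal, every head $(\epsilon,t,\xi)$ has the register $\xi=\xi_t$ determined by the records of its zone, and the word spelled is equivalent to $w'$.

In a word with these properties all pairs are admissible, so only the moves apply. Starts, steps and their inverses preserve the properties, because the $g_t$ are permutations. A flip occurs only when $\xi_{t_*}=0$. Then the records are correct, so the flip exchanges two factors $u^0\sim u^1$ in the word spelled. This proves the claim. Since $\xi_1=0$ and $w'$ is live, no null cell can appear.

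$(ii)$ The $k+1$ zones inside the row have legal patterns. A head with $t>1$ can always step backwards. When it reaches $t=1$ its register is zero, since the row is live, and the start can be undone. We may therefore make all inner blocks idle without changing the word $w'$ that they spell.

Suppose now that two adjacent inner blocks spell $u^0$, and that $u^0\sim u^1$. Choose a correct sequence of records whose bits $x^0$ are the present bits and whose bits $x^1$ spell $u^1$. Start with $\epsilon=0$, lay down these records, and step to time $t_*$. Then flip, step back to time $1$, and undo the start. The two blocks are idle again and spell $u^1$. Hence every word equivalent to $w'$ is spelled by idle blocks in a word equivalent to our row. If $w'$ were dead, a null cell would appear.

$(iii)$ The first inequality follows from $(i)$. A live word of length at least $n(k+3)$ contains $k+2$ consecutive blocks, so the second follows from $(ii)$.

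$(iv)$ The addresses show that $2n$ divides the length $|w|$. The two-sided word $\cdots www\cdots$ has legal patterns and spells a word of period $|w|/n$. All finite factors of the latter are live, by $(ii)$.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Proposition \ref{prop:algebra}]
Take $\Theta=2^{\lceil\sqrt N\rceil}$. The rules of \S\ref{sub:test} and \S\ref{sub:sim} can be written down for any normalized machine $\EE$, whatever it computes. We only need that $\Theta\geq4(N+1)$ and that a cell fits in $N-1$ bits, and both hold for large $N$. Call the resulting system $\Sy(\EE,N)$.

The relation of $\Sy(\EE,N)$ can be decided in time polynomial in $N$ and the length of the code of $\EE$. Indeed, finding $\pi(t)$ and evaluating $g_t$ take some arithmetic on integers of $O(N)$ bits and a look at the transition table of $\EE$. The machine $\EE$ is never run.

Consider the following polynomial time procedure $\Pi(\EE,M,y)$. Here $y$ is a string of $4N$ bits, viewed as two words of length two over $\Sigma_N$. If $M$ halts within $N$ steps, or if $\Sy(\EE,N)$ is not defined, accept. Otherwise accept exactly when the two words are related in $\Sy(\EE,N)$.

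By Kleene's recursion theorem \cite[\S6.1]{Si}, we can compute from $M$ a normalized machine $\EE$ with $\EE(y)=\Pi(\EE,M,y)$ for all $y$. This machine prints its own code and then runs $\Pi$, so we also obtain an explicit polynomial bound on its running time. For every $N$ it decides the relation of a system $\Sy_N$ on $\Sigma_N$.

As $\Theta$ grows faster than any polynomial in $N$, we can compute $N_0$ such that, for $N\ge N_0$, the system $\Sy(\EE,N)$ is defined and $\EE$ stops within $\Theta$ steps on inputs of length $4(N+1)$. For each $N\ge N_0$ there are then two cases.
\begin{itemize}
\item If $M$ halts within $N$ steps, all two-letter words are related in $\Sy_N$, and $\hgt(\Sy_N)=1$.
\item If not, Lemma \ref{lemm:sim} applies with $\Sy=\Sy_N$ and $\Sy'=\Sy_{N+1}$.
\end{itemize}
Let $B_M$ be the algebra of $\Sy_{N_0}$. If $M$ halts, descending induction on $N$ shows that $\hgt(\Sy_{N_0})$ is finite. If $M$ does not halt, then $\hgt(\Sy_{N_0})\geq2^k\,\hgt(\Sy_{N_0+k})\ge2^k$ for all $k$. This proves $(i)$. For $(ii)$, suppose that some nonempty word has all its powers live in some $\Sy_N$ with $N\geq N_0$. Then $N$ falls under the second case, and a shortest such word contradicts Lemma \ref{lemm:sim} $(iv)$.
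\end{proof}

\section{Pro-$p$ groups and Lie algebras}\label{sec:three}

\subsection{The Steinberg relations}

Let $A$ be a quadratic algebra. Let $V(A)$ be the space of $5\times5$ matrices with entries in $A_1$ and zero diagonal. We give it a basis of elementary matrices $aE_{ij}$. Set
$$W(A)=\ker\big(\Lambda^2V(A)\to M_5(A_2),\quad v\wedge v'\mapsto vv'-v'v\big).$$

\begin{lemm}\label{lemm:steinberg}
Let $\g$ be a graded Lie algebra over $\F_p$ generated by $\g_1$. Suppose given a linear surjection $V(A)\to\g_1$ under which the bracket vanishes on $W(A)$. Then there are graded linear maps $e_{ij}:A\to\g$, for $1\le i\ne j\le5$, such that
\begin{align}
[e_{ij}(a),e_{kl}(b)]&=0&&(j\ne k,\ i\ne l),\label{eq:st1}\\
[e_{ij}(a),e_{jl}(b)]&=e_{il}(ab)&&(i\ne l).\label{eq:st2}
\end{align}
Moreover $\g$ is spanned by the $e_{ij}(a)$ and the $h_{ij}(a,b):=[e_{ij}(a),e_{ji}(b)]$.
\end{lemm}

\begin{proof}
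We first define the $e_{ij}$ on words in a basis of $A_1$, and prove (\ref{eq:st1}) and (\ref{eq:st2}), by induction on the total length $m$. For a basis element $a$, let $e_{ij}(a)$ be the image of $aE_{ij}$. In length two, (\ref{eq:st2}) defines $e_{il}(ab)$. That this is independent of $j$, and that (\ref{eq:st1}) holds, follow from the definition of $W(A)$.

Let $m\ge3$. In (\ref{eq:st1}) we may assume by symmetry that $a=a'a''$. Choose $s\notin\{i,j,k,l\}$. By induction $e_{ij}(a)=[e_{is}(a'),e_{sj}(a'')]$, and both entries commute with $e_{kl}(b)$. This gives (\ref{eq:st1}).

Next fix $i\neq l$ and a word $w$ of length $m$. For $0<\mu<m$ and $j\notin\{i,l\}$, let $X(\mu,j)$ be the left side of (\ref{eq:st2}) when $w=ab$ and $a$ has length $\mu$. If $w=abc$ and $i,j,k,l$ are distinct, the Jacobi identity and the induction hypothesis give
$$[e_{ij}(a),e_{jl}(bc)]=[e_{ij}(a),[e_{jk}(b),e_{kl}(c)]]=[e_{ik}(ab),e_{kl}(c)].$$
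So $X(\mu,j)=X(\mu',k)$ whenever $\mu\ne\mu'$ and $j\ne k$. There are at least two values of $\mu$ and three values of $j$, so all the $X(\mu,j)$ are equal. Their common value is $e_{il}(w)$.

Extend the $e_{ij}$ linearly to the free algebra on $A_1$. Their common kernel is an ideal, by (\ref{eq:st2}). It contains the quadratic relations of $A$, by the definition of $W(A)$. So the $e_{ij}$ are defined on $A$.

For the last assertion we show that the span is stable under bracketing with each $e_{kl}(c)$. Only $[h_{ij}(a,b),e_{kl}(c)]$ needs attention, and we may assume $a$ and $b$ are words. If $\{i,j\}\ne\{k,l\}$, this bracket lies in $e_{kl}(A)$ by the Jacobi identity, (\ref{eq:st1}) and (\ref{eq:st2}). It therefore suffices to express $h_{ij}(a,b)$ through elements $h_{i'j'}$ with $\{i',j'\}\ne\{i,j\}$. Let $i,j,s,s'$ be distinct. If $a$ and $b$ have length one, then
$$h_{ij}(a,b)=h_{is'}(a,b)+h_{sj}(a,b)-h_{ss'}(a,b),$$
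because the same relation holds for matrices. Otherwise, as $h_{ij}(a,b)=-h_{ji}(b,a)$, we may assume $a=a'a''$. The Jacobi identity then gives $h_{ij}(a,b)=h_{is}(a',a''b)+h_{sj}(a'',ba')$.
\end{proof}

\subsection{Groups modelled on a quadratic algebra}

Let $B$ be a quadratic algebra, and let $\TT$ be the free algebra on $\nu$ generators of degree one. Their Segre product is
$$A=\bigoplus_{m\ge1}B_m\otimes\TT_m.$$
It is a quadratic algebra, whose relations are those of $B$ tensored with $\TT_2$. Put
$$\kappa=\dim V(B),\qquad V=V(A)=V(B)\otimes\TT_1,\qquad d=\dim V=\kappa\nu.$$

\begin{defi}\label{defi:model}
A pro-$p$ group $G$ is {\it modelled on} $B$ if, for some $C\geq1$ and some $\nu>20C\kappa^5$,
\begin{enumerate}
\item[$(i)$] $G/\gamma_3(G)\cong H_{W}$, where $W(A)\subseteq W\subseteq\Lambda^2V$ and $\dim W/W(A)\le Cd$;
\item[$(ii)$] $r(G)\le Cd^2$.
\end{enumerate}
\end{defi}

Nothing is assumed about the terms of degree three or more in the relations of $G$.

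\begin{theo}\label{theo:criterion}
Let $G$ be modelled on $B$. Then $G$ is finite if and only if $B$ is finite-dimensional.
\end{theo}

\begin{proof}
The Lie ring $\gr(G)$ is generated by $\gr_1(G)=V$, so it is an $\F_p$-Lie algebra with finite homogeneous components. Lemma \ref{lemm:steinberg} applies to it. If $B$ is finite-dimensional, then so are $A$ and $\gr(G)$. As $\bigcap_m\gamma_m(G)=1$, the group $G$ is finite.

Suppose now that $B$ is infinite-dimensional. Choose a minimal presentation $\FF_d\to G$ lifting the map $x_i\mapsto(v_i,0)\in H_W$, with a set $Y$ of at most $Cd^2$ relators. The Magnus map $x_i\mapsto1+v_i$ sends $y\in Y$ to a series $1+\sum_{m\geq1}y^{(m)}$, with $y^{(m)}\in V^{\otimes m}$. Embed $\Lambda^2V$ in $V^{\otimes2}$ by $v\wedge v'\mapsto v\otimes v'-v'\otimes v$. The description (\ref{eq:relators}) of the kernel of $\FF_d\to H_W$ gives
\begin{equation}\label{eq:low}
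y^{(1)}=0,\qquad y^{(2)}\in W+\sum_i\F_p\,v_i\otimes v_i.
\end{equation}

Since $V^{\otimes m}=V(B)^{\otimes m}\otimes\TT_m$, an element of $V^{\otimes m}$ has $\kappa^m$ coordinates in $\TT_m$. Let $I$ be the ideal of $\TT$ generated by the coordinates of
\begin{itemize}
\item the vectors in a basis of a complement of $W(A)$ in $W$, and
\item all the $y^{(m)}$ with $y\in Y$ and $m\ge3$.
\end{itemize}
The number $n_m$ of these generators in degree $m$ satisfies $n_2\le Cd\kappa^2$, and $n_m\le Cd^2\kappa^m$ for $m\geq3$. Take $t=2/\nu$, so that $\kappa t\le1/2$. Then
$$1-\nu t+\sum_{m\ge2}n_mt^m\ \le\ -1+\frac{4C\kappa^3}{\nu}+\frac{16C\kappa^5}{\nu}\ <\ 0.$$
By the Golod--Shafarevich theorem for graded algebras \cite{GS}, \cite{Er}, this inequality implies that $\TT/I$ is infinite-dimensional. So $(\TT/I)_m\ne0$ for all $m\geq1$.

Consider the homomorphism of complete graded algebras
$$\varphi:\ \prod_{m\ge0}V^{\otimes m}\longrightarrow\F_p\oplus\prod_{m\ge1}M_5(B_m)\otimes(\TT/I)_m.$$
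In degree $m$ it is the tensor product of the matrix multiplication $V(B)^{\otimes m}\to M_5(B_m)$ with the projection $\TT_m\to(\TT/I)_m$. It kills $W(A)$ by definition. It kills each $v_i\otimes v_i$, because an off-diagonal elementary matrix has square zero. By (\ref{eq:low}) and the choice of $I$, it kills every $y^{(m)}$. Hence $x_i\mapsto1+\varphi(v_i)$ defines a representation of $G$.

If $G$ were finite, the augmentation ideal of $\F_p[G]$ would be nilpotent, and $\varphi(V^{\otimes m})$ would vanish for large $m$. But for every $m$ there are $b_1,\dots,b_m\in B_1$ with $b_1\cdots b_m\ne0$, and then $(b_1E_{12})(b_2E_{21})(b_3E_{12})\cdots\ne0$ in $M_5(B_m)$. Thus in degree $m$ the map $\varphi$ is a tensor product of two nonzero maps, and is nonzero. So $G$ is infinite.
\end{proof}

\subsection{Analytic quotients}

\begin{theo}\label{theo:FM}
Let $G$ be modelled on $B$. Suppose $B_1$ has a basis in which every nonempty word is nilpotent. Then every infinite quotient $Q$ of $G$ satisfies
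$$\dim\gr_m(Q)>m/20\qquad\text{for all }m\ge1.$$
Consequently no open subgroup of $G$ has an infinite $p$-adic analytic quotient.
\end{theo}

\begin{proof}
Apply Lemma \ref{lemm:steinberg} to the infinite-dimensional Lie algebra $\g=\gr(Q)$. The common kernel $J$ of the twenty maps $e_{ij}$ is a graded ideal of $A$, and
$$\dim(A/J)_m\le20\dim\g_m.$$
By the last assertion of the lemma, $A/J$ is infinite-dimensional.

Tensor the given basis of $B_1$ with a basis of $\TT_1$. Every nonempty word in the resulting basis of $A_1$ is nilpotent. Order the words of each length lexicographically. Call a word {\it reduced} if its image in $A/J$ is not in the span of the smaller words of the same length. The reduced words form a basis of $A/J$, and factors of reduced words are reduced. By K\"onig's lemma there is an infinite word all of whose finite factors are reduced. It is not ultimately periodic, since every word is nilpotent. By the theorem of Morse and Hedlund \cite{MH}, such an infinite word has at least $m+1$ distinct factors of length $m$. So $\dim(A/J)_m\ge m+1$, which gives the inequality.

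A pro-$p$ group is $p$-adic analytic exactly when it has finite rank, and finite rank passes to subgroups and extensions \cite{DDMS}. Suppose $U$ is open in $G$ and $U/U'$ is infinite and analytic. After shrinking $U$ we may assume that it is normal in $G$. Let $U''$ be the intersection of the finitely many conjugates of $U'$. Then $Q=G/U''$ is infinite and has finite rank, so $\dim\gr_m(Q)$ is bounded. This is a contradiction.
\end{proof}

\section{Applications to tame Galois groups}\label{sec:four}

Throughout this section $B=B_M$ is the algebra of Proposition \ref{prop:algebra}. Once $\nu$ is chosen, $A$, $\kappa$, $V$ and $d$ are as in \S\ref{sec:three}.

\subsection{Class field towers}

\begin{theo}[Theorems \ref{ThA} and \ref{ThC}]
One can compute from $M$ a totally real number field $L_M$, of $p$-power degree and tamely ramified over $\Q$, such that $G_{L_M,\emptyset}$ is open in a group modelled on $B_M$. The group $G_{L_M,\emptyset}$ is finite if and only if $M$ halts, and none of its open subgroups has an infinite $p$-adic analytic quotient.
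\end{theo}

\begin{proof}
Take $C=p$ and $\nu=20p\kappa^5+1$. Let $p^a$ be the smallest power of $p$ exceeding $\binom d2$, and choose a prime $\ell\equiv1$ mod $2p^a$. The subfield $K$ of $\Q(\mu_\ell)$ of degree $p^a$ is totally real and is ramified only at $\ell$. By Lemma \ref{lemm:cft} $(iii)$ its class number is prime to $p$. Its unit rank is $p^a-1\ge\dim\Lambda^2V$.

Apply Proposition \ref{prop:realize} with $W=W(A)$, and let $L_M$ be the resulting field. The group $G_{L_M,\emptyset}$ is open in $\Gamma$, and
$$r(\Gamma)\le2d+p\binom d2\le pd^2.$$
So $\Gamma$ is modelled on $B_M$. We conclude by Proposition \ref{prop:algebra} and Theorems \ref{theo:criterion} and \ref{theo:FM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorB}]
Each layer of a $p$-class field tower is computable, so a computable bound on the length of finite towers would decide finiteness. For the second part, let $M$ search for a contradiction in ZFC. If ZFC is consistent, the tower of $L_M$ is infinite. A proof of this in ZFC would show that $M$ does not halt, contrary to G\"odel's second incompleteness theorem.
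\end{proof}

\subsection{A fixed base field}

\begin{prop}\label{prop:ST}
Let $K$ be any number field. One can compute from $M$ finite sets $S$ and $T$, with $S$ tame, such that $G_{K,S}^T$ is modelled on $B_M$.
\end{prop}

\begin{proof}
Take $C=2$, and take $\nu>40\kappa^5$ so large that $d\ge[K:\Q]$ and $d\geq d(G_{K,\emptyset})$. Adding a tame prime to $S$ raises $d(G_{K,S})$ by at most one. By Lemma \ref{lemm:cft} $(i)$ we can therefore find $S$ with $d(G_{K,S})=d$, and then $r(G_{K,S})\le2d$. Fix a minimal presentation $\FF_d\to G_{K,S}$.

Let $R$ be the kernel of $\FF_d\to H_{W(A)}$, and set $R^*=R^p[R,\FF_d]$, an open normal subgroup of $\FF_d$. Let $y$ run over the elements (\ref{eq:relators}) for $W(A)$; there are at most $d^2$ of them. For each $y$, Chebotarev's theorem gives a prime outside $S$ that has a Frobenius in $G_{K,S}$ equal to the image of some $y'\in yR^*$. This is a condition in a computable finite quotient of $G_{K,S}$. Let $T$ be the set of these primes.

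The group $G=G_{K,S}^T$ is the quotient of $G_{K,S}$ by the relations $y'$, so $r(G)\le2d+d^2\le2d^2$. The $y'$ and $\gamma_3(\FF_d)$ generate $R/R^*$, hence they normally generate $R$. So $G/\gamma_3(G)$ is the quotient of $H_{W(A)}$ by the images of the at most $2d$ relators of $G_{K,S}$. These images lie in the central subgroup $\Phi(H_{W(A)})=\Lambda^2V/W(A)$. Both conditions of Definition \ref{defi:model} hold.
\end{proof}

With Proposition \ref{prop:algebra} and Theorems \ref{theo:criterion} and \ref{theo:FM}, this proves Theorem \ref{ThE} except for its last sentence.

\subsection{Virtually Golod--Shafarevich groups}

\begin{lemm}\label{lemm:semi}
There is a procedure which, given $K$, a finite tame set $S$ and a finite set $T$, terminates exactly when $G=G_{K,S}^T$ is finite. There is another which terminates exactly when $G$ is virtually Golod--Shafarevich.
\end{lemm}

\begin{proof}
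The quotients of $G$ by its iterated Frattini subgroups $\Phi^j(G)$ are computable by class field theory. The group $G$ is finite exactly when two consecutive ones agree. This is the first procedure.

From the same quotients we can list the open subgroups $U$ of $G$ and compute each $U/D_c(U)$. Indeed, if $\Phi^i(G)\subseteq U$, then $\Phi^{i+j}(G)\subseteq D_{2^j}(U)$. By Lemma \ref{lemm:cft} $(i)$ and the Reidemeister--Schreier theorem, $r(U)$ is at most the computable number
$$b(U)=[G:U]\,\big(d(G_{K,S})+[K:\Q]+\#T\big).$$
A {\it certificate} consists of an open subgroup $U$, an integer $c\ge2$, a surjection $\FF_n/D_c(\FF_n)\to U/D_c(U)$, nontrivial elements $w_1,\dots,w_s$ normally generating its kernel, and a rational $t\in(0,1)$, such that
\begin{equation}\label{eq:cert}
1-nt+\sum_{j}t^{\deg w_j}+(n+b(U))\,t^c<0.
\end{equation}
The second procedure searches for a certificate. We must show that one exists exactly when $G$ is virtually Golod--Shafarevich.

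Suppose $U$ has a Golod--Shafarevich presentation. Decreasing $t$ slightly, we may take it rational. For large $c$, the finitely many relators of degree less than $c$ give a certificate.

Conversely, given a certificate, lift the surjection to $\FF_n\to U$, with kernel $R$. As $D_c(\FF_n)$ maps onto $D_c(U)$, each $w_j$ lifts to an element $y_j\in R$, of the same degree. The space $R/R^p[R,\FF_n]$ has dimension $n-d(U)+r(U)\le n+b(U)$. It is spanned by the $y_j$ and the image of $R\cap D_c(\FF_n)$. So $R$ is normally generated by the $y_j$ and at most $n+b(U)$ elements of degree at least $c$. By (\ref{eq:cert}), $U$ is Golod--Shafarevich.
\end{proof}

\begin{theo}[Theorem \ref{ThD} and the end of Theorem \ref{ThE}]
For infinitely many of the fields $L_M$, the group $G_{L_M,\emptyset}$ is infinite and is not virtually Golod--Shafarevich. For fixed $K$, the same is true of $G_{K,S}^T$ for infinitely many of the pairs $(S,T)$ of Proposition \ref{prop:ST}.
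\end{theo}

\begin{proof}
Suppose there were only finitely many such fields, up to isomorphism. Given $M$, test whether $L_M$ is one of them; if it is, $M$ does not halt. If it is not, run the two procedures of Lemma \ref{lemm:semi} on $G_{L_M,\emptyset}$ in parallel. Exactly one of them terminates, and this tells us whether $M$ halts. We would thus have solved the halting problem. The argument for the pairs $(S,T)$ is the same.
\end{proof}

\end{document}
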